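# Mean curvature flow with surgery beyond the Andrews–Baker cone

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $F:M^n\to\mathbb R^{n+m}$ be an immersion of a closed connected manifold, with second fundamental form $A$ and mean curvature vector $H$. The codimension is arbitrary. Call a manifold *standard* if it is diffeomorphic to $S^n$ or to a finite connected sum of copies of $S^{n-1}\times S^1$ and the twisted bundle $S^{n-1}\tilde\times S^1$.

### Previous results

Huisken and Sinestrari [HS] constructed mean curvature flow with surgery for two-convex hypersurfaces. In higher codimension, Andrews and Baker [AB] showed that $|A|^2<c|H|^2$ is preserved if $c\le 4/(3n)$. Baker and Nguyen went further for surfaces in $\mathbb R^4$, using the normal curvature.

Using [AB] and Naff's planarity estimate, Lynch and Nguyen [LN] constructed a flow with surgery, and showed that $M$ is standard, in two cases:

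- $n\ge8$ and $c=\frac1{n-2}$;
- $n=5,6,7$ and $c=\frac{3(n+1)}{2n(n+2)}$. (The numerator $3(n+2)$ in their §2.2 is a misprint; see their §5.)

They conjecture that $c=1/(n-2)$ is not preserved for $n<8$.

On the topological side, the condition with $c=1/(n-2)$ forces the homology to vanish in degrees $2,\dots,n-2$ (Lawson–Simons, Xin). It also implies positive isotropic curvature (Gu–Xu). Ricci flow classifies manifolds of positive isotropic curvature in dimension four (Hamilton, Chen–Zhu, Chen–Tang–Zhu) and in high dimensions (Brendle and Huang for $n\ge12$, Z. Chen for $n\ge9$). These are the best results I know; I could not search the literature.

### New results

Let $X$ be the trace-free part of $A$ and put $u=H/\sqrt n$. Taking the maximum over orthonormal pairs, define
$$\mu=\tfrac1{\sqrt2}\max|A(e_1,e_1)-A(e_2,e_2)|,\qquad \rho=\sqrt{|X|^2-\mu^2},$$
$$\Phi=|X|^2-\tfrac18(\mu-\sqrt3\rho)_+^2 .$$
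Thus $\frac78|X|^2\le\Phi\le|X|^2$.

**Theorem A.** *Let $n\ge4$ and suppose that*
$$\Phi<\theta_n|u|^2,\qquad \theta_n=\min\{\tfrac25,\tfrac2{n-2}\}.\tag{1}$$
*Then there is a mean curvature flow with surgery starting from $F$ which terminates after finitely many steps, and $M$ is standard. In particular this holds if*
$$|A|^2<\min\{\tfrac1{n-2},\tfrac7{5n}\}\,|H|^2 .$$

More precisely, there is a $\Lambda$ with the following property for all small $\ell>0$. Surgery takes place when $\max|H|$ reaches $2\Lambda/\ell$, on disjoint necks of radius $\ell$. After discarding copies of $S^n$, $S^{n-1}\times S^1$ and $S^{n-1}\tilde\times S^1$, we have $\max|H|<\Lambda/\ell$.

| $n$ | 4 | 5 | 6 | 7 |
|---|---|---|---|---|
| previous $c$ | $1/3$ ([AB]; no necks form) | $9/35$ | $7/32$ | $4/21$ |
| Theorem A | $7/20$ | $7/25$ | $7/30$ | $1/5$ (sharp) |

For $n\ge8$, the pointwise condition (1) is strictly weaker than that of [LN].

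**Theorem B.** *For every $n\ge4$, if $|A|^2<\frac1{n-2}|H|^2$ then $M$ is standard.*

Both the constant and the dimension range are optimal, by the examples $S^{n-2}\times S^2$ and $\mathbb{RP}^2\times S^1$ in [LN].

**Proposition C.** *For $n\ge2$ and $c>4/(3n)$, the condition $|A|^2<c|H|^2$ is not preserved by the flow of closed submanifolds of $\mathbb R^{n+2}$.*

This proves the conjecture of [LN] and shows why a new cone is needed. For $n=4,5,6$ I do not construct the flow up to $c=1/(n-2)$; in those dimensions Theorem B is proved by a different method.

The main new ingredient is the invariance of (1). The surgery construction uses no planarity estimate. Its gradient estimate follows [HS, LN], its bending is Hamilton's, and its blow-up arguments use ideas of White, Perelman and Haslhofer–Kleiner.

### Standard facts

Assume $n\ge4$ until §7. Write $\Box=\nabla_t-\Delta$. In an orthonormal normal frame, $X=(X^\alpha)$ is a tuple of symmetric matrices, with Gram matrix $G_{\alpha\beta}=\langle X^\alpha,X^\beta\rangle$. By [AB],
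$$\Box X^\alpha=\dot X^\alpha:=\sum_\beta(G_{\alpha\beta}+u_\alpha u_\beta)X^\beta+\sum_\beta[X^\beta,[X^\beta,X^\alpha]],\qquad \Box u=\dot u:=Gu+|u|^2u,$$
$$\Box|\nabla^kA|^2\le-2|\nabla^{k+1}A|^2+C\sum_{a+b+c=k}|\nabla^aA||\nabla^bA||\nabla^cA||\nabla^kA|.\tag{2}$$
The inequality $|\nabla A|^2\ge\frac3{n+2}|\nabla H|^2$ gives $|\nabla X|^2\ge|\nabla u|^2$. A closed flow exists until $|A|$ blows up, which happens in finite time.

I also use interior derivative estimates, and pointed smooth compactness for immersions with local bounds on $A$ and its derivatives.

Where $H\ne0$, let $A^-$ be the part of $A$ orthogonal to $H$, and put
$$f=\Phi/|u|^2,\qquad \sigma=\tfrac1{n-1}-f .$$

## 2. The pinching function

The number $\mu=\mu(X)$ is the maximum of $\langle X,a\otimes\xi\rangle$ over unit normals $\xi$ and matrices $a=(e_1e_1^T-e_2e_2^T)/\sqrt2$. Fix a maximiser $P=a\otimes\xi$. Then $e_1,e_2$ are eigenvectors of $X^\xi$, and $\langle X^\eta,a\rangle=0$ for $\eta\perp\xi$. Hence
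$$X=\mu P+W,\qquad W=D\otimes\xi+B,\qquad |W|=\rho .$$
Here $D$ is diagonal with $D_1=D_2$, the tensor $B$ takes values in $\xi^\perp$, and every component of $W$ is orthogonal to $a$. By Cauchy–Schwarz,
$$|D_j-D_1|\le\sqrt{3/2}\,|D|.\tag{3}$$
We distinguish **Case I**, $\mu\le\sqrt3\rho$, from **Case II**, $\mu>\sqrt3\rho$.

Let $\mathcal Z$ be the set of trace-free tensors $Z$ with $|Z|\le1$ and $\mu(Z)\le\sqrt3/2$. It is invariant under $O(n)\times O(m)$. Put $\|X\|=\max_{Z\in\mathcal Z}\langle X,Z\rangle$.

**Lemma 1.** *We have $\Phi=\frac12|X|^2+\frac12\|X\|^2$. The maximum defining $\|X\|$ is attained at $Z=X/|X|$ in Case I, and at $Z=\frac{\sqrt3}2P+\frac W{2\rho}$ in Case II (with $0/0=0$).*

*Proof.* Case I is immediate. In Case II write
$$X=(\mu-\sqrt3\rho)P+(\sqrt3\rho P+W).\tag{4}$$
This gives
$$\|X\|\le\tfrac{\sqrt3}2(\mu-\sqrt3\rho)+2\rho=\tfrac12(\sqrt3\mu+\rho).$$
The stated $Z$ attains this value, whose square is $2\Phi-|X|^2$. It remains to check $\mu(Z)\le\sqrt3/2$ when $\rho>0$.

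Let $a'$ be a matrix of the same type as $a$, and put $c=|\langle a,a'\rangle|$ and $d=|D|/\rho$. By (3), the extreme eigenvalues of $\sqrt3|D|a\pm D$ occur at $e_1,e_2$. Pairing with $\pm a'$ therefore gives $|\langle D,a'\rangle|\le\sqrt3|D|(1-c)$. Also $|\langle B,a'\rangle|^2\le(1-c^2)|B|^2$. So the normal vector $\langle2Z,a'\rangle$ has squared length at most
$$3(c+d-cd)^2+(1-c^2)(1-d^2)=3-2(1-c)(1-d)(1+c+d-2cd)\le3.\qquad∎$$

**Lemma 2.** *Suppose $H\neq0$. If $\sigma\ge0$ then $\mathrm{Ric}\ge c(n)\sigma|H|^2$, and if $\sigma<0$ then $\mathrm{Ric}\ge-C(n)|\sigma||H|^2$. If $\sigma\ge0$ and $\mathrm{Ric}(e,e)=0$ for a unit vector $e$, then $A=\frac1{n-1}(g-e\otimes e)H$.*

*Proof.* Normalise $|u|=1$. The seminorm $\tau=|X(e,\cdot)|$ is at most $\sqrt{(n-1)/n}\,|X|$, and its value on $P$ is at most $1/\sqrt2$. In Case II, (4) then gives $\tau^2\le\frac{n-1}n\|X\|^2<\frac{n-1}n\Phi$. So in both cases $n\tau^2\le1-(n-1)\sigma$. By the Gauss equation,
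$$\mathrm{Ric}(e,e)=\tfrac{n-1}n+\tfrac{n-2}{\sqrt n}\langle u,X(e,e)\rangle-\tau^2\ge\big(\tfrac1{\sqrt n}-\tau\big)\big(\tfrac{n-1}{\sqrt n}+\tau\big).$$
The bounds follow. If $\sigma\ge0$ and $\mathrm{Ric}(e,e)=0$, we must be in Case I, with $A(e,e)=0$ and $|A|^2=|H|^2/(n-1)$. Equality in Cauchy–Schwarz gives the stated form of $A$. ∎

With $Z$ as in Lemma 1, put $Y=\frac12X+\frac12\langle X,Z\rangle Z$.

**Lemma 3.** *If $|u|=1$ and $\Phi\le\frac25$, then*
$$E:=\langle Y,\dot X\rangle-\Phi\langle u,\dot u\rangle\le-\tfrac12\big(1-\tfrac52\Phi\big)|A^-|^2 .$$

*Proof.* **A preliminary inequality.** For symmetric matrices $B^\alpha$ put $y=|B|^2$ and
$$R(B)=\sum_{\alpha,\beta}\big(\langle B^\alpha,B^\beta\rangle^2+|[B^\alpha,B^\beta]|^2\big).$$
Diagonalise their Gram matrix and let $y_1$ be its largest eigenvalue. From $|[b,b']|^2\le2|b|^2|b'|^2$ we get
$$R(B)\le2y^2-y_1^2\le y^2+2y(y-y_1).$$
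Suppose a quadratic form $\mathcal Q$ on symmetric matrices has one eigenvalue at most $L-y$ and all the others at most $L-3y$. Then
$$\sum_\alpha\mathcal Q(B^\alpha)+R(B)\le Ly.\tag{5}$$
Indeed, let $b$ be the exceptional unit eigenvector and $y'=\sum\langle b,B^\alpha\rangle^2\le y_1$. The left side of (5) is at most
$$(L-y)y'+(L-3y)(y-y')+y^2+2y(y-y')=Ly.$$

**Reduction to $\Phi=2/5$.** Put $T_{\alpha\beta}=\langle Y^\alpha,X^\beta\rangle$, so that $\operatorname{tr}T=\Phi$. Then $E=E_4-E_2$, where
$$E_4=\operatorname{tr}(TG)+\sum_{\alpha,\beta}\langle[X^\beta,X^\alpha],[X^\beta,Y^\alpha]\rangle-\Phi\,G(u,u),\qquad E_2=\operatorname{tr}T-T(u,u).$$
These are homogeneous in $X$ of degrees $4$ and $2$. The formulas below show that $T\ge\frac12G$, so $E_2\ge\frac12|A^-|^2$. By scaling $X$, it suffices to prove $E\le0$ when $\Phi=2/5$.

**Case I.** Here $Y=X$ and $\mu^2\le3/10$. In this case only, split $X=h\otimes u+B$ with $B=A^-$ and $h$ diagonal. With $x=|h|^2$ and $y=|B|^2=\frac25-x$,
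$$E=\sum\mathcal Q(B^\alpha)+R(B)-(1+x)y,\qquad \mathcal Q(b)=2\langle h,b\rangle^2+2|[h,b]|^2.\tag{6}$$
The nonzero eigenvalues of $\mathcal Q$ are among $2x$ and $2(h_i-h_j)^2$, $i<j$. Each is at most $\min\{4x,\frac65\}$, and any two sum to at most $6x$.

If $x\le\frac15$, then $E\le(4x+2y-1-x)y=(x-\frac15)y\le0$.

If $x\ge\frac15$, the largest eigenvalue is at most $2x+\frac35=1+x-y$, and the others are at most $3x\le1+x-3y$. So (5) gives $E\le0$.

**Case II.** If $\rho=0$, then $Y=\frac78X$, $\mu^2=\frac{16}{35}$, and $E=-\frac25(1-\mu^2)(1-\langle u,\xi\rangle^2)\le0$.

Otherwise put $s=\sqrt3\rho/\mu\in(0,1)$. Then
$$Y=\kappa_1\mu P+\kappa W,\qquad \kappa_1=\frac{7+s}8\le1\le\kappa=\frac{5s+3}{8s}.$$
The equation $\Phi=2/5$ reads $\mu^2=48/(5J)$, where $J=21+6s+5s^2$. Since $32s\le J\le32$,
$$\mu^2\ge\tfrac3{10},\qquad\sqrt3\mu\rho\le\tfrac3{10},\qquad\rho^2\le\tfrac1{10}.\tag{7}$$
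Put $k=\kappa_1/\kappa$, $z=|D|^2$, $y=|B|^2=\rho^2-z$, $x=\mu^2+z$ and $p=\sum\langle D,B^\alpha\rangle^2$. If $G_W$ is the Gram matrix of $W$, then
$$G=\mu^2\xi\xi^T+G_W,\qquad T=\kappa_1\mu^2\xi\xi^T+\kappa G_W.$$

The vector $u$ enters $E$ only through $S(u,u)$, where $S=T-\frac25G$. We have
$$(\kappa-\tfrac25)\rho^2=\tfrac{s(3s+5)}{40}\mu^2\le\tfrac15\mu^2\le\tfrac12(\kappa_1-\tfrac25)\mu^2 .$$
So if $t$ is the sine of the angle between $u$ and $\xi$,
$$S(u,u)-S(\xi,\xi)\le(\kappa-\tfrac25)\big(-2\rho^2t^2+2t\sqrt p+\rho^2t^2\big)\le\kappa p/\rho^2 .$$
Now expand $E$, using $T(\xi,\xi)=\frac25-\kappa y$ and $G(\xi,\xi)=x$. This gives
$$E/\kappa\le\sum\mathcal Q(B^\alpha)+R(B)-(1+x)y,$$
where
$$\mathcal Q(b)=(2+\rho^{-2})\langle D,b\rangle^2+\big\langle[\mu a+D,b],\,[(1+k)\mu a+2D,b]\big\rangle .$$
We check the hypothesis of (5) with $L=1+\mu^2\le1+x$.

The off-diagonal entry $(1,2)$ has eigenvalue $2(1+k)\mu^2$. This is at most $L-y$, because
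$$1-(1+2k)\mu^2-\rho^2=\frac{9(1-s)^2(19+5s)}{5(5s+3)J}\ge0 .$$
By (3) and (7), the remaining eigenvalues are at most:

- $(\mu+\sqrt{3z})^2\le\mu^2+\frac35+3z$ for entries $i\le2<j$;
- $4z$ for entries $2<i<j$;
- $1+2z$ on diagonal matrices.

Since $y+z\le\frac1{10}$ and $\mu^2\ge\frac3{10}$, each is at most $L-3y$. Hence $E\le0$. ∎

## 3. The maximum principle

Put $q_\theta=\theta|u|^2-\Phi$, where $0\le\theta\le2/5$.

**Proposition 4.** *Along a smooth flow, wherever $H\ne0$ and $q_\theta\ge0$,*
$$\Box q_\theta\ge\tfrac1{10}|\nabla A|^2+(1-\tfrac52\theta)|u|^2|A^-|^2\tag{8}$$
*in the barrier sense: at each such point, a smooth function touching $q_\theta$ from above satisfies (8). Consequently:*

*(a) The condition $q_\theta>0$ is preserved on closed flows.*

*(b) Let $\theta<2/5$. Suppose $H\neq0$ and $f\le\theta$ on a connected, possibly local, flow, with equality at a point after the initial time. Then the slice through that point is an open part of a round $S^{n-k}\times\mathbb R^k$, and $\theta=k/(n-k)$.*

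*Proof.* Extend the maximiser $Z$ by parallel transport, radially in space and then in time. It stays in $\mathcal Z$, and $\nabla Z$, $\Delta Z$ and $\nabla_tZ$ vanish at the point. By Lemma 1,
$$\tilde q=\theta|u|^2-\tfrac12|X|^2-\tfrac12\langle X,Z\rangle^2$$
touches $q_\theta$ from above. At the point,
$$\Box\tilde q\ge|\nabla X|^2-2\theta|\nabla u|^2+2\theta\langle u,\dot u\rangle-2\langle Y,\dot X\rangle .$$
Now (8) follows from $|\nabla u|\le|\nabla X|$, $\langle u,\dot u\rangle\ge0$, $f\le\theta$ and Lemma 3.

The weak and strong maximum principles hold for barrier supersolutions. The first gives (a). In (b), the second gives $q_\theta\equiv0$ up to the given time, so $\nabla A=0$ and $A^-=0$ by (8). The slice is then a hypersurface of some $\mathbb R^{n+1}$ with parallel second fundamental form, hence part of a round $S^{n-k}\times\mathbb R^k$ (Lawson).

For $1\le k\le n-1$ these cylinders have $\mu^2/|X|^2=\frac n{2k(n-k)}\le\frac23<\frac34$. So $\Phi=|X|^2$ at and near their second fundamental forms, and $f=k/(n-k)$. The case $k=0$ is trivial. ∎

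## 4. Surgery and a priori estimates

### The surgery

Let $\phi$ be the smooth function which vanishes for $\zeta\le0$ and has $\phi''(\zeta)=e^{-1/\zeta}$ for $\zeta>0$. Put $r=\sqrt{1-\phi}$.

The convex hypersurface $\{|x|^2+\phi(\zeta)=1\}\subset\mathbb R^n\times\mathbb R$ is a cylinder for $\zeta\le0$. It closes at an umbilic tip at a height between $1$ and $4$. For $\zeta>0$, away from the tip, the ratio of its meridian curvature to its other principal curvatures is
$$\frac{r'^2+\phi''/2}{1+r'^2}\in(0,1).$$
Hence $|A|^2<|H|^2/(n-1)$, and so $\sigma>0$, wherever $\zeta>0$.

A *neck of radius $\ell$* is a region parametrised diffeomorphically by $S^{n-1}\times[-100,100]$ as follows. After a rigid motion and scaling by $1/\ell$, the immersion is $(\omega,z,0)+w$, with $w$ normal to the cylinder and $\|w\|_{C^4}\le\delta$.

*Surgery* removes the part $|z|<10$. On the left, with $\zeta=z+10$, it inserts the *cap*
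$$(r(\zeta)\omega,z,0)+\chi(\zeta)w,$$
closed up by its tip. Here $\chi$ is a fixed cutoff, equal to $1$ for $\zeta\le\frac12$ and to $0$ for $\zeta\ge1$. The right side is treated symmetrically.

Topologically, this undoes a connected sum or removes a summand $S^{n-1}\times S^1$ or $S^{n-1}\tilde\times S^1$. So if all components after surgery are standard, so were all components before it.

**Lemma 5.** *For small $\delta$ there are $\zeta_0,c_0,C_0>0$ with the following properties.*

*(a) On a cap, $\sigma\ge c_0$ where $\zeta\ge\zeta_0$. Where $\zeta\le\zeta_0$, the surgery does not decrease $\sigma$.*

*(b) On necks and caps, $C_0^{-1}\le\ell|H|\le C_0$ and $\ell^2|\nabla A|+\ell^3|\nabla^2A|\le C_0$. Each cap lies within distance $6\ell$ of its tip. On necks, $f>\frac1{2(n-1)}$.*

*(c) Surgery decreases volume.*

*Proof.* Near the cylinder, $f=|X|^2/|u|^2$ is a smooth function of the 2-jet. Its derivative with respect to the vanishing principal curvature is $-2n/(n-1)^2$.

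As $\zeta\downarrow0$ we have $\phi,\phi'=o(\phi'')$. So surgery changes the 2-jet by $-\frac12\phi''\omega$ in the $\partial_z^2$ entry, up to $o(\phi'')$. By the mean value theorem, $f$ does not increase for $\zeta\le\zeta_0$ if $\zeta_0$ and $\delta$ are small.

The rest of (a), and (b), follow from closeness to the model after decreasing $\delta$. For (c), each model cap has volume at most $5|S^{n-1}|$, while the removed cylinder has volume $20|S^{n-1}|$. ∎

### Admissible flows

Fix this $\delta$, an immersion $F$ satisfying (1), and $\theta\in(\frac1{n-1},\theta_n)$ with $f<\theta$ initially. Choose $t_0>0$ within the smooth existence time. Choose $\ell_0\le\sqrt{t_0}$ so that no neck of radius at most $\ell_0$ exists during $[0,t_0]$.

An *admissible flow* starts from $F$ and is smooth except at finitely many times. At those times, surgery is performed on disjoint necks and some components are discarded. All its surgeries have one radius $\ell\le\ell_0$, which may depend on the flow. Its *slices* include those immediately before and immediately after surgery.

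By Proposition 4(a) and Lemma 5, every admissible flow has $H\ne0$ and $f<\theta$. **All constants below are uniform over admissible flows.**

**Lemma 6.** *We have $|\nabla^kA|\le C_k|H|^{k+1}$ for every $k\geq 1$. There is also an $\varepsilon_0>0$ such that, if a neck undergoes surgery at time $t$, its part $|z|\le50$ has evolved smoothly since time $t-\varepsilon_0\ell^2$.*

*Proof.* Let $q=q_{2/5}$, which is comparable to $|A|^2$ and to $|H|^2$, and let $v=|\nabla A|^2$. The ratio $v/q^2$ is bounded initially and on caps. At a new maximum elsewhere, replace $q$ by its barrier. There $\nabla v/v=2\nabla q/q$, so (2) and (8) give
$$0\le\frac{\Box v}v+\frac{|\nabla v|^2}{2v^2}-\frac{2\Box q}q\le C|A|^2-\frac v{5q}.$$
This proves the case $k=1$.

Put $v_k=|\nabla^kA|^2/|H|^{2k+2}$. Suppose $k\ge2$ and $v_0,\dots,v_{k-1}$ are bounded. By (2),
$$\Box v_k\le|H|^2(-v_{k+1}+Cv_k+C),\qquad\Box v_{k-1}\le|H|^2(-v_k+C).$$
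Also $|\nabla v_i|\le C|H|(\sqrt{v_iv_{i+1}}+v_i)$. For a large constant $\Gamma$, Young's inequality gives
$$\Box\big[(\Gamma+v_{k-1})v_k\big]\le|H|^2(-\tfrac12v_k^2+C').$$
So $v_k$ is bounded provided it is bounded on caps. For $k=2$ this holds by Lemma 5(b). In particular,
$$\big|\nabla|H|^{-1}\big|\le C,\qquad\big|\partial_t|H|^{-2}\big|\le C,\qquad|\nabla_tA|\le C|H|^3.\tag{9}$$

Now suppose the second assertion first fails at time $t$. Then the part $|z|\le50$ meets a cap inserted less than $\varepsilon_0\ell^2$ earlier. By minimality of $t$, that cap has not been modified since. If $\varepsilon_0$ is small, (9) shows that it still lies within $12\ell$ of its tip, and that $f<\frac1{2(n-1)}$ at the tip. But then the tip lies on the neck, contradicting Lemma 5(b).

Interior estimates now bound all derivatives of $w$ on $|z|\le20$. Thus every $v_k$ is bounded on caps, and the induction continues. ∎

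A *blow-up sequence* is a sequence of points $x_j$ in slices of admissible flows with $|H|(x_j)\to\infty$. We rescale so that $|H|(x_j)=1$. The sequence is *regular* if, after rescaling, a ball of fixed radius about $x_j$ has evolved smoothly for a fixed preceding time.

**Lemma 7.** *(a) Every blow-up sequence has $\liminf\sigma(x_j)\ge0$.*

*(b) If $\sigma(x_j)\to0$ and $\ell_j|H|(x_j)\to\infty$, the rescaled slices subconverge to a complete round $S^{n-1}\times\mathbb R$.*

*Proof.* Let $\Theta\le\theta$ be the supremum of $\limsup f(x_j)$ over all blow-up sequences. A diagonal sequence attains it.

If a regular sequence attains $\Theta$, Lemma 6 yields a local limit flow with $f\le\Theta$ and equality at the final base point. By Proposition 4(b),
$$\text{the final slice is part of }S^{n-k}\times\mathbb R^k,\quad\text{and}\quad\Theta=k/(n-k).\tag{10}$$

Suppose $\Theta>\frac1{n-1}$, and let $f(x_j)\to\Theta$. If no subsequence is regular, then at rescaled distance $o(1)$ from $x_j$ there are points inserted by a surgery a rescaled time $o(1)$ earlier. By Lemma 6 and (9), we may replace $x_j$ by these points at the moment of insertion. By Lemma 5(a), they have $\zeta\le\zeta_0$, and $f$ is at least as large at the corresponding points before surgery. Those points form a regular sequence, by Lemma 6.

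So (10) holds in either case. This is impossible for $\frac1{n-1}<\Theta<\frac2{n-2}$, which proves (a).

In (b) we have $\Theta=\frac1{n-1}$. Caps have $\ell|H|\le C_0$, so by (9) the sequence is regular, with a radius depending only on the constants in (9). By (10), balls of this fixed radius converge to cylinder pieces with $|H|=1$ and $\sigma=0$. Points in these balls satisfy the hypotheses of (b) again. Iterating gives convergence on balls of every radius. ∎

**Lemma 8.** *Let $N$ be a complete connected immersed submanifold with $H\ne0$ and $\sigma\ge0$.*

*(a) If $N$ contains a geodesic line, it is a round $S^{n-1}\times\mathbb R$.*

*(b) If $N$ is compact, it is diffeomorphic to $S^n$.*

*Proof.* (a) By Lemma 2 and the Cheeger–Gromoll splitting theorem, there is a parallel unit field $e$, and $A=\frac1{n-1}(g-e\otimes e)H$. Given $v$, take a unit vector $v'\perp v,e$. The Codazzi equation gives $\nabla_vH=(n-1)\nabla_{v'}A(v,v')=0$. Thus $\nabla A=0$ and $A^-=0$, and $N$ is the cylinder.

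(b) Run the smooth flow from $N$. By Proposition 4, $f\le\frac1{n-1}$ persists. It becomes strict at once, because $N$ is compact. So $f\le\theta'<\frac1{n-1}$ from some time on.

Lemma 6 applies with $N$ as initial data. Define $\Theta$ as above, using only this flow. All its blow-up sequences are regular, so (10) forces $\Theta=0$. Rescaling at curvature maxima gives a complete umbilic limit with $H\neq0$, that is, a round sphere. Hence $N\cong S^n$. ∎

## 5. Proof of Theorem A

Take $\Lambda>C_0$ and $\ell$ small, and repeat the following steps.

1. Flow until $\max|H|=2\Lambda/\ell$.
2. Perform surgery on a maximal family of disjoint necks of radius $\ell$.
3. Discard every component containing a point with $|H|\ge\Lambda/\ell$.

Each round discards at least one component. That component has $|A|\le C\Lambda/\ell$, hence volume at least $c(\ell/\Lambda)^n$. Volume never increases, so nothing is left after finitely many rounds. It remains to identify the discarded components.

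### Step 1. For some $\Lambda$ and all small $\ell$, discarded components have $|H|>1/(\Lambda\ell)$

Otherwise, for $\Lambda=j\to\infty$ there are counterexamples $N_j$ with $\ell_j$ as small as we please. Rescale the neck radius to $1$, so that $|H|\le2j$. By Lemmas 7(a) and 2, we can let $\ell_j\to0$ so fast that $\mathrm{Ric}\ge-1$ wherever $|H|\ge1/j$.

Join a point with $|H|\ge j$ to a point with $|H|\le1/j$ by a minimising geodesic. Choose $p_j$ on it with $|H|(p_j)=n-1$. By (9), for each fixed $R$ and all large $j$, we have $|H|>1/j$ on $B(p_j,R)$, and hence $\mathrm{Ric}\ge-1$ there.

*Claim: $|H|$ is uniformly bounded on $B(p_j,R)$ for each $R$.*

The curvature is bounded near $p_j$, so $\operatorname{vol}B(p_j,1)$ is bounded below. By Bishop–Gromov there is a $v>0$ with
$$\operatorname{vol}B(x,s)\ge vs^n\qquad\text{for }x\in B(p_j,R+2),\ s\le1.\tag{11}$$
A cylinder does not have Euclidean volume growth. So Lemma 7 gives $\eta,K>0$ such that $\sigma\ge\eta$ at all points of $B(p_j,R+2)$ where $|H|\ge K$.

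If the claim fails, rescale at a maximum point of $(R+1-d(p_j,\cdot))|H|$. We obtain a complete limit with $\sigma\ge\eta$, which has Euclidean volume growth by (11). Let $d$ be the distance from its base point. By (9) and Lemma 2, $\mathrm{Ric}\ge c(1+d)^{-2}$. The index form then gives, along minimising geodesics and for $d\ge1$,
$$\Delta d\le\frac{n-1}d-\frac1{d^2}\int_0^dt^2\,\mathrm{Ric}(\gamma',\gamma')\,dt\le\frac{n-1-c'}d$$
with $0<c'<1$. So balls of radius $s$ have volume $O(s^{n-c'})$. This contradiction proves the claim.

Thus $(N_j,p_j)$ has a complete limit, and both ends of the geodesic go to infinity. By Lemmas 7(a) and 8(a), the limit is the unit cylinder.

What remains of each chosen neck lies within bounded distance of a tip, where $f=0$. These remnants therefore leave every bounded ball about $p_j$. So for large $j$ there is a neck of radius $1$ about $p_j$, disjoint from all the chosen necks. This contradicts maximality.

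### Step 2. For this $\Lambda$ and small $\ell$, each discarded component is $S^n$, $S^{n-1}\times S^1$ or $S^{n-1}\tilde\times S^1$

Take discarded components $N_j$ with $\ell_j\to0$, rescaled by $1/\ell_j$. This sequence is *tame*, meaning that:

- $|H|$ is bounded above and below by positive constants;
- $A$ and all its derivatives are uniformly bounded;
- $\liminf_j\inf\sigma\ge0$.

By Lemma 8, a tame sequence of bounded diameter eventually consists of manifolds diffeomorphic to $S^n$. Also, a tame sequence based at midpoints of minimising geodesics of diverging length subconverges to a cylinder.

Only to determine the topology, perform surgery on a maximal disjoint family of necks of arbitrary radii in $N_j$. The radii are bounded above and below, so the family is finite. By Lemma 5 and the derivative bounds, any sequence of the resulting components is again tame.

Their diameters are bounded, since otherwise a cylindrical limit would contradict maximality as in Step 1. So for large $j$ all these components are spheres. Hence $N_j$ is standard, and $\pi_1N_j$ is free.

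If $\pi_1N_j\ne1$, the universal cover contains a line. The covers form a tame sequence. Thus, for large $j$, the ball of radius $100n\Lambda$ about any point of the line is close to a ball in a cylinder of radius at most $n\Lambda$, with the line close to a generator.

Consequently no point of the cover has distance exactly $10n\Lambda$ from the line. The cover therefore lies within that distance of the line and has linear volume growth. So $\pi_1N_j$ has rank one, and there is just one summand.

Reversing the surgeries shows that $M$ is standard. Finally, $|A|^2<c|H|^2$ is equivalent to $|X|^2<(nc-1)|u|^2$, and $\Phi\le|X|^2$. This gives the last assertion of Theorem A. ∎

## 6. Proof of Theorem B

Theorem A covers $n\ge7$. Let $n\in\{4,5,6\}$.

### Homotopy groups

Fix $2\le p\le n-2$ and an orthonormal frame. Put $H_1=\sum_{i\le p}A_{ii}$, $H_2=H-H_1$ and $\beta=\sum_{i\le p<j}|A_{ij}|^2$. Since
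$$\frac{|H_1|^2+|H_2|^2}{n-2}+2\beta\le|A|^2<\frac{|H_1+H_2|^2}{n-2},$$
we have
$$\langle H_1,H_2\rangle>(n-2)\beta\ge2\beta.\tag{12}$$

Let $\varphi^a_s$ be the gradient flows on $M$ of the ambient coordinate functions. The Lawson–Simons trace formula [LS] states that
$$\sum_a\frac{d^2}{ds^2}\Big|_{s=0}|d\varphi_s^a(e_1\wedge\dots\wedge e_p)|=2\beta-\langle H_1,H_2\rangle .$$
So for a small fixed $s$, the average $p$-Jacobian of the finitely many maps $\varphi^a_{\pm s}$ is at most some $\lambda<1$ on every tangent $p$-plane.

We iterate, as in work of Howard and Wei. Any Lipschitz map from a finite $p$-complex to $M$ is then homotopic to maps of arbitrarily small $p$-volume.

Triangulate $M$. Federer–Fleming projection deforms such a map into the $p$-skeleton, multiplying its volume by at most a constant. If the volume is small, the image misses an interior point of every $p$-simplex, so the map deforms into the $(p-1)$-skeleton.

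Apply this to the inclusions of the skeleta for $p=n-2,\dots,2$. The inclusion of the $(n-2)$-skeleton then factors, up to homotopy, through a graph. Therefore
$$\pi:=\pi_1M\text{ is free},\qquad\pi_pM=0\quad(2\le p\le n-2).$$

### Dimension four

By the Gauss equation and (12) with $p=2$,
$$R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\ge\langle H_1,H_2\rangle-2\beta>0.$$
So $M$ has positive isotropic curvature. By Hamilton and Chen–Zhu [Ha, CZ], a closed four-manifold with positive isotropic curvature and no essential incompressible space form is diffeomorphic to a connected sum of copies of $S^4$, $\mathbb{RP}^4$ and the two $S^3$-bundles over $S^1$.

Since $\pi$ is torsion-free, there is no such space form and no $\mathbb{RP}^4$ summand.

### Dimensions five and six

We use surgery theory; compare Gadgil–Seshadri [GS] for the orientable case. If $\pi=1$, then $M$ is a homotopy sphere, hence diffeomorphic to $S^n$ (Smale, Kervaire–Milnor). Otherwise, let $M_0$ be the standard manifold with the same fundamental group and the same orientation character $w$.

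*Homotopy type.* Both universal covers are $(n-2)$-connected and noncompact. By Poincaré duality, the only nonzero reduced homology of each is $H_{n-1}\cong H^1(\pi;\mathbb Z\pi)$, with module structure twisted by $w$. Thus $\pi_{n-1}M_0\cong\pi_{n-1}M$ as modules.

Up to homotopy, $M_0$ is a wedge of circles and $(n-1)$-spheres with one $n$-cell attached. Map the wedge to $M$ using the isomorphisms on $\pi_1$ and $\pi_{n-1}$. The attaching map goes to zero, so the map extends over $M_0$. By Whitehead's theorem it is a homotopy equivalence.

*Homeomorphism type.* We have $\mathrm{Wh}(\pi)=0$ (Stallings). The topological surgery exact sequence [KS, R] is
$$H_{n+1}(M_0;\mathbf L^w)\to L_{n+1}(\mathbb Z\pi,w)\to\mathcal S^{\rm TOP}(M_0)\to H_n(M_0;\mathbf L^w)\to L_n(\mathbb Z\pi,w).$$
Here $\mathbf L$ is the 1-connective quadratic $L$-spectrum, so $\pi_i\mathbf L=0$ for $i\le1$.

The outer maps factor through the assembly maps $H_i(B\pi;\mathbf L^w)\to L_i(\mathbb Z\pi,w)$. Since $B\pi$ is a graph, these are isomorphisms for $i\ge2$, by Cappell [C].

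The map $M_0\to B\pi$ is $(n-1)$-connected, so $H_i(B\pi,M_0;\mathbf L^w)=0$ for $i\le n+1$. Hence the first map in the sequence is onto and the last is injective. The structure set is a point, and $M$ is homeomorphic to $M_0$.

*Smooth type.* In dimensions five and six, smooth structures up to isotopy are classified by $[M_0,\mathrm{TOP}/\mathrm O]=H^3(M_0;\mathbb Z/2)$ [KS]. This group vanishes, so $M$ is diffeomorphic to $M_0$. ∎

## 7. Proof of Proposition C

Put $Q=|A|^2-c|H|^2$. Choose $x,y>0$ with $x+y=nc-1$ and $3x+y>1$. Let $b=(e_1e_2^T+e_2e_1^T)/\sqrt2$, and define $A_*$ by
$$u=\xi_1,\qquad X=\sqrt x\,a\otimes\xi_1+\sqrt y\,b\otimes\xi_2 .$$
Then $Q(A_*)=0$. At a point where $A=A_*$, $\nabla A=0$ and $\Delta Q=0$, the computation in (6) gives
$$\partial_tQ=2y(3x+y-1)>0.\tag{13}$$
We construct a closed submanifold with such a point and with $Q<0$ elsewhere.

**A local graph.** For the graph of $w:\mathbb R^n\to\mathbb R^2$, with coordinates $v$, the quantity $Q[w]$ is a smooth function of $(Dw,D^2w)$. Its derivative at $(0,A_*)$ in the direction $(0,S\xi_1)$ is $-\langle K,S\rangle$, where $K=2(c|H|I-A_*^{\xi_1})$. This matrix is diagonal with positive trace, so some $K_{ii}>0$.

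The operator $\langle K,D^2\cdot\rangle$ maps quartic forms onto quadratic forms. Hence we can add a quartic to $\frac12A_*(v,v)$ to obtain an even function $w_*$ with $Q[w_*]=O(|v|^4)$.

Put $s=v_i^2+\epsilon\sum_{j\ne i}v_j^2$, and let $\psi_\eta(s)=\int_0^s t^2(t^2+\eta^2)^{-1}dt$. Then $0\le s\psi_\eta''\le2\psi_\eta'$. For small fixed $\epsilon$ this gives
$$\langle K,D^2(\psi_\eta\circ s)\rangle\ge K_{ii}\psi_\eta',\qquad|D^2(\psi_\eta\circ s)|\le C\psi'_\eta .$$
So for small fixed $\tau>0$, the graph of $w_\eta=w_*+\tau\psi_\eta(s)\xi_1$ satisfies
$$Q[w_\eta]\le C|v|^4-\tfrac12\tau K_{ii}\psi_\eta'(s)$$
near the origin. Thus $Q[w_\eta]<0$ on a fixed punctured ball for all small $\eta\ge0$. For $\eta>0$, (13) applies at the origin. For $\eta=0$, we have $Q[w_0]<0$ at the origin too.

**Closing up.** Let $w_S$ be the local graph of a round sphere with mean curvature along $\xi_1$. The set $\{Q<0,\ H\in\mathbb R_+\xi_1\}$ is convex and contains both $D^2w_S(0)$ and $D^2w_0(0)$.

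Choose a logarithmic cutoff $\chi$, equal to $1$ near $0$ and supported in a small ball, with $|v||D\chi|+|v|^2|D^2\chi|$ small. Replacing $w_S$ by $w_S+\chi(w_0-w_S)$ gives a closed submanifold with $Q<0$ that contains the germ of $w_0$.

As $\eta\to0$, $w_\eta\to w_0$ smoothly away from the origin. So a further fixed cutoff replaces this germ by that of $w_\eta$, for small $\eta>0$, while keeping $Q<0$ away from the origin.

By (13), the flow of this submanifold has $Q>0$ somewhere at a positive time. Adding a small positive multiple of $|v|^2\xi_1$, cut off away from the origin, makes the initial inequality strict everywhere. By continuous dependence on the initial data, the later violation persists. ∎

## References

- [AB] B. Andrews, C. Baker, *Mean curvature flow of pinched submanifolds to spheres*, J. Differential Geom. 85 (2010).
- [C] S. Cappell, *Mayer–Vietoris sequences in Hermitian K-theory*, Lecture Notes in Math. 343 (1973); *A splitting theorem for manifolds*, Invent. Math. 33 (1976).
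- [CZ] B.-L. Chen, X.-P. Zhu, *Ricci flow with surgery on four-manifolds with positive isotropic curvature*, J. Differential Geom. 74 (2006).
- [GS] S. Gadgil, H. Seshadri, *On the topology of manifolds with positive isotropic curvature*, Proc. Amer. Math. Soc. 137 (2009).
- [Ha] R. Hamilton, *Four-manifolds with positive isotropic curvature*, Comm. Anal. Geom. 5 (1997).
- [HS] G. Huisken, C. Sinestrari, *Mean curvature flow with surgeries of two-convex hypersurfaces*, Invent. Math. 175 (2009).
- [KS] R. Kirby, L. Siebenmann, *Foundational Essays on Topological Manifolds, Smoothings, and Triangulations*, Princeton, 1977.
- [LN] S. Lynch, H. T. Nguyen, *High codimension mean curvature flow with surgery* (the source paper).
- [LS] H. B. Lawson, J. Simons, *On stable currents and their application to global problems in real and complex geometry*, Ann. of Math. 98 (1973); Euclidean version: Y. L. Xin, Sci. Sinica Ser. A 27 (1984).
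- [R] A. Ranicki, *Algebraic L-theory and Topological Manifolds*, Cambridge, 1992.
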